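\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\zz}{\mathbb{Z}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\flow}{flow}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{The Directed Flow-Cut Gap:\\ New Lower Bounds from Overlapping Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{directed flow-cut gap} is the largest possible ratio between the minimum multicut and the maximum multicommodity flow of a directed graph.
Chuzhoy and Khanna (STOC '07) showed that it is $\widetilde\Omega(n^{1/7})$ on $n$ nodes.
Their bound is now known to follow from the graphs that give lower bounds for reachability preservers.

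Our first contribution is a lower bound of $n^{2/9-o(1)}$, which holds in acyclic graphs and extends to directed sparsest cut.
We keep the convexity argument used for reachability preservers, but we let the critical paths overlap at every scale.
An $L^2$ induction over the scales shows that a cut cannot take advantage of these overlaps.

Our second contribution is a nearly optimal bound in terms of the number $k$ of demand pairs.
For every $\eps>0$, the gap reaches $k^{1-\eps}$ on graphs of size polynomial in $k$.
The gap never exceeds $k$, and the known construction approaching this value has exponential size.
\end{abstract}

\section{Introduction}

This paper is about the cost of destroying long paths in directed graphs.
Consider an $n$-node graph in which at most $n$ edges are marked as removable, together with some demand pairs $(s,t)$ that we wish to disconnect.
Suppose that every path joining a demand pair uses at least $n^{1/5}$ removable edges.
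If the graph is undirected, we can disconnect all the pairs by removing $O(n^{4/5}\log n)$ edges \cite{GVY96}.
If it is directed, can we at least get by with $n^{0.99}$ edges?
We will see that the answer is no: sometimes $n^{1-o(1)}$ edges have to go.

Questions like this one ask how much of the max-flow min-cut theorem survives when there are many commodities.
They are measured by the following quantity.

\begin{definition}[Flow-Cut Gap]
Let $G$ be a directed graph with edge capacities and let $P$ be a set of demand pairs.
A \emph{multicut} is a set of edges whose removal leaves no $s\leadsto t$ path for any $(s,t)\in P$.
We write $\cut(G,P)$ for the least total capacity of a multicut, and $\flow(G,P)$ for the largest total flow that can be routed simultaneously between demand pairs.
The \emph{gap} of the instance is $\cut(G,P)/\flow(G,P)$.
\end{definition}

By duality, this ratio is also the integrality gap of the standard linear program for Directed Multicut.
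In undirected graphs its worst-case value is $\Theta(\log |P|)$ \cite{LR99,GVY96}.
In directed graphs even the correct exponent of $n$ is unknown.

\subsection{Lower Bounds in the Number of Nodes}

Our main result is the following.

\begin{theorem}\label{thm:n}
For all sufficiently large $n$, there is an instance on an $n$-node directed acyclic graph with gap at least
$$\frac{n^{2/9}}{2^{O(\sqrt{\log n})}}.$$
\end{theorem}

To our knowledge, this is the first improvement to the exponent $1/7$ of Chuzhoy and Khanna \cite{CK09}.
Table \ref{tab:history} lists the earlier bounds.

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Gap} & \textbf{Notes} & \textbf{Citation}\\
\midrule
$O(\sqrt{n\log n})$ & & Cheriyan, Karloff, and Rabani \cite{CKR05}\\
$O(\sqrt n)$ & & Gupta \cite{Gupta03}\\
$\widetilde O(n^{11/23})$ & & Agarwal, Alon, and Charikar \cite{AAC07}\\
$\le n^{1/3+o(1)}$ & & Bodwin and Samborska \cite{BS26}\\
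\midrule
$\Omega(k)$ & $n$ exponential in $k$ & Saks, Samorodnitsky, and Zosin \cite{SSZ04}\\
$\widetilde\Omega(n^{1/7})$ & & Chuzhoy and Khanna \cite{CK09}\\
$\ge n^{2/9-o(1)}$ & & \textbf{this paper}\\
$\ge k^{1-\eps}$ & $n$ polynomial in $k$ & \textbf{this paper}\\
\bottomrule
\end{tabular}
\caption{\label{tab:history} Bounds on the worst-case directed flow-cut gap, for $n$ nodes and $k$ demand pairs.}
\end{table}

The same bound holds for sparsest cut.
The \emph{sparsity} of an edge set is its capacity divided by the number of demand pairs that it disconnects.
The \emph{maximum concurrent flow} is the largest $\mu$ for which all pairs can simultaneously route $\mu$ units.

\begin{corollary}\label{cor:sparse}
There are $n$-node acyclic instances in which the minimum sparsity exceeds the maximum concurrent flow by a factor of $n^{2/9-o(1)}$.
\end{corollary}

\subsection{Lower Bounds in the Number of Demand Pairs}

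With $k$ demand pairs the gap is at most $k$, since we can take a minimum cut for each pair separately.
Saks, Samorodnitsky, and Zosin \cite{SSZ04} showed that this cannot be improved in general.
However, their graphs are so large that $k=O(\log n/\log\log n)$.
This leaves open a bound such as $\sqrt{k}\cdot\mathrm{polylog}(n)$, or more generally $k^{1-c}\, n^{o(1)}$ for some $c>0$.
We rule out all such bounds.

\begin{theorem}\label{thm:k}
For every $\eps>0$ and infinitely many $k$, there is an acyclic instance with $k$ demand pairs, $k^{O(1/\eps)}$ nodes, and gap at least $k^{1-\eps}$.
\end{theorem}

\subsection{The Connection to Reachability Preservers}

A \emph{reachability preserver} is a subgraph that keeps all demand pairs connected.
Abboud and Bodwin \cite{AB18} proved lower bounds on the size of these subgraphs using layered graphs with many edge-disjoint \emph{critical paths}, each of which is the only path between its endpoints.
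They asked whether such graphs could also strengthen lower bounds in approximation algorithms.
Their question concerned Directed Steiner Network, and our results concern its cut counterpart.

Bodwin, Hoppenworth, and Trabelsi \cite{BHT23} made one such connection precise.
If $n$ nodes and $n$ demand pairs can force a reachability preserver to have $\beta$ edges, then the flow-cut gap on $\beta$ nodes is $\widetilde\Omega(\beta/n)$.
The known value $\beta=\Omega(n^{7/6})$ recovers the exponent $1/7$.
Obtaining Theorem \ref{thm:n} in this way would require $\beta\ge n^{9/7-o(1)}$.

We instead modify the graphs themselves.
We keep two ideas from \cite{AB18}.
One is a linear potential function that controls all paths by convexity, which goes back to \cite{Behrend46,CE06}.
The other is to let many parallel critical paths share a source node, which is what makes Theorem \ref{thm:k} possible.
We give up edge-disjointness.
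Our paths overlap heavily, and the height that certifies their length is stored in the same coordinate that enforces convexity.
Both changes save nodes.
The difficulty they create is that one deleted edge may now help to cut many demand pairs, and the main work is to show that a cut gains little from this.

How far does this go?
We do not determine the true exponent, which now lies between $2/9$ and $1/3$.
Also, our theorems are integrality gaps, and we do not obtain a new hardness of approximation result.

\subsection{Related Work}

Chuzhoy and Khanna \cite{CK09} combine a convex labeling scheme with layered graphs whose layers are chosen at random for each direction.
Our random offsets play the role of their random layers.
Overlapping critical paths, and the use of separate coordinates for separate direction choices, appear in lower bounds for shortcut sets starting with Hesse \cite{Hesse03}.
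Closest to our paths are those of Bodwin and Hoppenworth \cite{BH23}, in which the available edge vectors change from layer to layer, so that similar directions separate only rarely.
See \cite{VXX24,HXX25} for developments of this idea.
Finally, our analysis of cuts is modeled on arguments for Kakeya sets, namely the $L^2$ method of C\'ordoba \cite{Cordoba77} and induction on scales as in \cite{BCT06}.
No results from that area are needed.
The only outside result used in our proofs is a standard bound on the norm of a random matrix.

\section{The Construction}\label{sec:construction}

Both theorems follow from one construction with a dimension parameter $d$.
Throughout, $d$ is fixed, and implicit constants may depend on it.

\begin{theorem}\label{thm:general}
Let $d\ge1$, let $m$ be sufficiently large, and let $L=2^{dm^2}$.
There is an acyclic instance with $n$ nodes, $k$ demand pairs, and gap at least $L/2^{O(m)}$, where
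$$n\le L^{\frac{d+5}{2}+\frac 2d}\cdot 2^{O(m)}\qquad\text{and}\qquad L\le k\le L^{1+\frac2d}\cdot 2^{O(m)}.$$
\end{theorem}

\paragraph{Intuition.}
The basic object is a \emph{ladder}: a grid whose horizontal axis is time and whose vertical axis is height.
Horizontal edges cannot be cut, and vertical edges have unit capacity.
A demand asks to climb $L$ units.
To block a ladder, one must cut a vertical edge at every time, and these edges must form a nondecreasing \emph{staircase}.
A staircase contains a $1/L$ fraction of the vertical edges of its ladder.

We overlay $L$ families of ladders, called \emph{types}, on the same vertical edges.
If the staircases of different types are mostly disjoint, then together they contain a large fraction of all vertical edges.
To force this, we shift the ladders of each type up and down by random amounts as time passes.
A staircase has a total rise of less than $L$ with which to follow these shifts.
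In a window of $w$ time steps it can typically adjust by about $w$ units at most.
We therefore make about $w$ classes of types separate within every such window, using shifts of size about $w$.

The shifts create a danger.
A path could move from type to type, gaining height from the shifts without using vertical edges.
We prevent this with $d$ \emph{lateral} coordinates and a convex penalty for changing lateral speed.
For $d=2$, the time coordinate and the two lateral coordinates will have ranges of roughly $L$, $L$, and $L^{1/2}$, and the height will have range roughly $L^2$.
This gives $n\approx L^{9/2}$.

\subsection{Trajectories}

Write $[a]=\{0,\dots,a-1\}$, and set
$$B=2^m,\qquad K=dm,\qquad L=B^K,\qquad T=LB^2.$$
A \emph{time} is an element of $[T]$.
A \emph{type} is a string $\theta=(\theta_1,\dots,\theta_K)\in[B]^K$, so there are $L$ types.
We write points of $\zz^{d+1}$ as $(y,z)$, with lateral part $y\in\zz^d$ and height $z$.
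The lateral unit vectors are $e_1,\dots,e_d$, and the vertical unit vector is $e$.

The indices $\ell=1,\dots,K$ are called \emph{levels}.
Each level can be written uniquely as $\ell=(g-1)m+j$ with $1\le g\le d$ and $1\le j\le m$.
It will use the lateral coordinate $g$.
Define
$$p_\ell(\theta)=\sum_{a=1}^{j}\theta_{(g-1)m+a}\,B^{j-a}\in[B^j],\qquad q_g(\theta)=p_{gm}(\theta)\in[B^m].$$
Thus $p_\ell(\theta)=\lfloor q_g(\theta)/B^{m-j}\rfloor$, and the last base-$B$ digit of $p_\ell(\theta)$ is $\theta_\ell$.
The \emph{velocity} of $\theta$ at level $\ell$ is
$$v_\ell(\theta)=p\,e_g-2B^{(g+1)m-j}\,p(p+1)\,e,\qquad\text{where } p=p_\ell(\theta).$$

For each level we also fix a table of \emph{offsets} $S_\ell:[B]\times[B]\to[B^\ell]$.
Everything in this section holds for arbitrary tables, and we will choose them in Lemma \ref{lem:mix}.
The \emph{trajectory} of $\theta$ is $X_\theta(i)=\sum_{\ell=1}^K X^\ell_\theta(i)$, where
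\begin{equation}\label{eq:traj}
X^\ell_\theta(i)=r\,v_\ell(\theta)+S_\ell(r\bmod B,\ \theta_\ell)\,e,\qquad r=\lfloor i/B^{\ell-1}\rfloor.
\end{equation}
Notice that $X^\ell_\theta(i)$ depends on the type only through $\theta_1,\dots,\theta_\ell$, and on the time only through $\lfloor i/B^{\ell-1}\rfloor$.

To describe the range of the trajectories, set
$$W_g=mTB^{1-(g-1)m},\qquad W=\prod_{g=1}^d W_g,\qquad Z=3KTB^{2m+1}.$$

\begin{lemma}\label{lem:range}
For every type $\theta$ and time $i$, the $g$th lateral coordinate of $X_\theta(i)$ lies in $[0,W_g]$, and its height lies in $[-Z,Z]$.
\end{lemma}
\begin{proof}
In (\ref{eq:traj}) we have $r\le TB^{1-\ell}$, $p\le B^j$, and $p(p+1)\le B^{2j}$.
So level $\ell$ contributes between $0$ and $TB^{1-\ell+j}=W_g/m$ to coordinate $g$, and there are $m$ levels that use this coordinate.
Its contribution to the height has absolute value at most
$$TB^{1-\ell}\cdot 2B^{(g+1)m+j}+B^\ell=2TB^{2m+1}+B^\ell\le Z/K.\qedhere$$
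\end{proof}

\subsection{The Graph and Its Demand Pairs}

The \emph{inner nodes} of $G$ are the pairs $(i,x)$, where $i$ is a time and $x=(y,z)$ satisfies $y_g\in[2W_g]$ for all $g$ and $-Z\le z\le 2Z$.
We include the following edges whenever both endpoints are inner nodes.
\begin{itemize}
\item \emph{Rungs} $(i,x)\to(i,x+e)$, of capacity $1$.
\item For each type $\theta$, \emph{rails} $(i-1,x)\to\bigl(i,\ x+X_\theta(i)-X_\theta(i-1)\bigr)$, of infinite capacity.
\end{itemize}
The number of rungs is $3\cdot 2^d\,TWZ$.

Next, each type $\theta$ is given a linear function $\lambda_\theta$ and a \emph{potential} $\phi_\theta$:
$$\lambda_\theta(y,z)=z+\sum_{g=1}^d 2B^{gm}\bigl(2q_g(\theta)+1\bigr)y_g,\qquad \phi_\theta(i,x)=\lambda_\theta\bigl(x-X_\theta(i)\bigr).$$
For each type $\theta$ and each integer $0\le u\le 6Z/L$, we create two new nodes $s_{\theta,u}$ and $t_{\theta,u}$, which form a demand pair.
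We add edges of infinite capacity
\begin{itemize}
\item from $s_{\theta,u}$ to every inner node at time $0$ with $\phi_\theta\le uL/2$, and
\item to $t_{\theta,u}$ from every inner node at time $T-1$ with $\phi_\theta\ge (u+1)L/2$.
\end{itemize}
This completes the instance $G,P$.
The graph is acyclic, since rails increase the time, while rungs keep the time fixed and increase the height.
The infinite capacities are only a convenience.
Replacing them by the number of rungs does not change the minimum multicut, because the rungs will turn out to form a multicut.

\subsection{The Maximum Flow Is Small}

The next lemma is the convexity argument.

\begin{lemma}\label{lem:potential}
For every type $\theta$, the potential $\phi_\theta$ increases by exactly $1$ along every rung, and does not increase along any rail.
\end{lemma}
\begin{proof}
The claim for rungs holds because $\lambda_\theta(e)=1$.
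Along a rail of type $\theta'$ that enters time $i$, the potential changes by
$$\sum_{\ell=1}^K\Bigl(\lambda_\theta\bigl(X^\ell_{\theta'}(i)-X^\ell_{\theta'}(i-1)\bigr)-\lambda_\theta\bigl(X^\ell_{\theta}(i)-X^\ell_{\theta}(i-1)\bigr)\Bigr).$$
We show that no term is positive.
Fix $\ell=(g-1)m+j$, and write $p=p_\ell(\theta)$, $p'=p_\ell(\theta')$, and $q=q_g(\theta)$.
If $B^{\ell-1}$ does not divide $i$, then both increments are zero.
If $p'=p$, then $v_\ell(\theta')=v_\ell(\theta)$ and $\theta'_\ell=\theta_\ell$, so the increments are equal.

In the remaining case, each increment is a velocity plus a vertical vector of length less than $B^\ell$.
We have
$$\lambda_\theta\bigl(v_\ell(\theta')\bigr)=2B^{gm}\psi(p')\quad\text{and}\quad\lambda_\theta\bigl(v_\ell(\theta)\bigr)=2B^{gm}\psi(p),$$
where $\psi(a)=(2q+1)a-B^{m-j}a(a+1)$.
For an integer $a$, the difference $\psi(a)-\psi(a-1)=2q+1-2B^{m-j}a$ is odd.
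It is positive exactly when $a\le\lfloor q/B^{m-j}\rfloor=p$.
Hence $\psi(p')\le\psi(p)-1$.
The term is therefore at most $-2B^{gm}+2B^\ell$, which is not positive since $\ell\le gm$.
\end{proof}

\begin{lemma}\label{lem:flow}
$\flow(G,P)\le 6\cdot 2^d\,TWZ/L$.
\end{lemma}
\begin{proof}
All interior nodes of an $s_{\theta,u}\leadsto t_{\theta,u}$ path are inner nodes.
Between the first and the last of them, $\phi_\theta$ increases by at least $L/2$.
By Lemma \ref{lem:potential}, the path uses at least $L/2$ rungs.
So each unit of flow consumes at least $L/2$ of the $3\cdot 2^d\,TWZ$ units of rung capacity.
\end{proof}

\section{Every Multicut Is Large}\label{sec:cut}

We now show that, for a good choice of offsets, a multicut must contain a $2^{-O(m)}$ fraction of the rungs.
A multicut of finite capacity consists only of rungs, so we consider only these.

\subsection{Ladders and Staircases}

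A \emph{ladder} is a triple $(\theta,y,b)$, where $\theta$ is a type, $y\in[W_1]\times\dots\times[W_d]$, and $b\in[Z/L]$.
There are $N=WZ/L$ ladders of each type.
The nodes of the ladder are
$$\nu(i,h)=\bigl(i,\ X_\theta(i)+(y,\,bL+h)\bigr),\qquad i\in[T],\quad 0\le h\le L.$$
By Lemma \ref{lem:range}, these are inner nodes.
The graph contains all the rails $\nu(i-1,h)\to\nu(i,h)$ and all the rungs $\nu(i,h)\to\nu(i,h+1)$.

\begin{lemma}\label{lem:stair}
Let $D$ be a multicut.
For every ladder, there is a nondecreasing function $h:[T]\to[L]$ such that, at every time $i$, the rung leaving $\nu(i,h(i))$ belongs to $D$.
\end{lemma}
\begin{proof}
Let $\varphi=\lambda_\theta(y,bL)$, so that $\phi_\theta(\nu(i,h))=\varphi+h$.
We have
$$0\le\varphi\le Z+\sum_{g=1}^d 4B^{(g+1)m}W_g=Z+4KTB^{2m+1}\le 3Z.$$
Put $u=\lceil 2\varphi/L\rceil\le 6Z/L$.
Then $\varphi\le uL/2$ and $\varphi+L\ge(u+1)L/2$.
So there is an edge from $s_{\theta,u}$ to $\nu(0,0)$, and an edge from $\nu(T-1,L)$ to $t_{\theta,u}$.
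It follows that $\nu(0,0)$ cannot reach $\nu(T-1,L)$ once $D$ is removed.

Let $h(i)$ be the largest $h$ such that $\nu(0,0)$ can reach $\nu(i,h)$ within the ladder while avoiding $D$.
Rails are never removed, so $h(i)$ is defined, nondecreasing, and less than $L$.
By maximality, the rung leaving $\nu(i,h(i))$ is in $D$.
\end{proof}

Given $D$, we call this function the \emph{staircase} of the ladder.
Its \emph{position} at time $i$ is the point $X_\theta(i)+(y,bL+h(i))$.
Most of the time a staircase is nearly flat at every scale, in the following sense.

\begin{definition}[Windows and Steadiness]
An \emph{$\ell$-window} is a set of times of the form $\{wB^\ell,\dots,(w+1)B^\ell-1\}$.
A staircase is \emph{$\ell$-steady} at time $i$ if it rises by less than $B^{\ell-1}$ between the first and last times of the $\ell$-window containing $i$.
\end{definition}

\begin{lemma}\label{lem:steady}
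For each staircase, there are at least $T/2$ times at which it is $\ell$-steady for every level $\ell$.
\end{lemma}
\begin{proof}
The total rise is less than $L$, so the staircase is unsteady in at most $L/B^{\ell-1}$ of the $\ell$-windows.
These windows contain at most $LB=T/B$ times.
Summing over the levels excludes at most $KT/B\le T/2$ times.
\end{proof}

\subsection{Choosing the Offsets}

We will measure the overlap of staircases by $L^2$ norms.
From now on we reduce positions modulo $Z$ in every coordinate, and so we work with functions on the finite group $\Gamma=(\zz/Z\zz)^{d+1}$.
The graph itself is unchanged.
Let $\|f\|^2=\sum_{x\in\Gamma}|f(x)|^2$, and let $\tau_wf(x)=f(x-w)$ denote translation by $w$.
The operator
$$M_a=\frac1a\sum_{s=0}^{a-1}\tau_{se}$$
averages over $a$ consecutive heights.
These operators commute with each other and with translations, and they do not increase norms.

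\begin{lemma}\label{lem:scales}
If $f\ge0$ and $a\le a'$, then $a\|M_af\|^2\le a'\|M_{a'}f\|^2$.
\end{lemma}
\begin{proof}
Expanding the square gives $a\|M_af\|^2=\sum_{|s|<a}(1-|s|/a)\langle f,\tau_{se}f\rangle$.
The inner products are nonnegative, so this expression is nondecreasing in $a$.
\end{proof}

We use the following standard estimate.
It is obtained by applying \cite[Theorem 4.4.5]{Vershynin18} to the real and imaginary parts of the matrix.

\begin{theorem}[\cite{Vershynin18}]\label{thm:matrix}
There is an absolute constant $C_0$ with the following property.
A random $B\times B$ complex matrix whose entries are independent, have mean zero, and have modulus at most $2$ has operator norm at most $C_0\sqrt B$ with probability at least $1-4\exp(-B)$.
\end{theorem}

For a prefix $\alpha\in[B]^{\ell-1}$ and a digit $c\in[B]$, we write $X^\ell_{\alpha c}$ for the common value of $X^\ell_\theta$ over all types that begin with $\alpha c$.
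All expectations below over indices are uniform averages.
The next lemma says that $B$ functions, carried along these $B$ trajectories for one window, are nearly orthogonal apart from their averages at height scale $B^\ell$.

\begin{lemma}\label{lem:mix}
The offsets can be chosen so that the following holds.
For every level $\ell$, prefix $\alpha\in[B]^{\ell-1}$, and $\ell$-window $J$, and for all functions $f_0,\dots,f_{B-1}$ on $\Gamma$,
$$\E_{i\in J}\Bigl\|\E_{c}\ \tau_{X^\ell_{\alpha c}(i)}f_c\Bigr\|^2\ \le\ \frac{2C_0^2}{B}\E_c\|f_c\|^2+2\E_c\|M_{B^\ell}f_c\|^2.$$
\end{lemma}
\begin{proof}
Choose all entries $S_\ell(r,c)\in[B^\ell]$ independently and uniformly at random.
Fix $\ell,\alpha,J$.
The window $J$ consists of $B$ intervals of length $B^{\ell-1}$, indexed by $r\in[B]$.
On the $r$th interval, (\ref{eq:traj}) gives
$$X^\ell_{\alpha c}(i)=w_{r,c}+S_\ell(r,c)\,e,$$
where the vector $w_{r,c}$ does not depend on the random choices.
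The mean of the random operator $\tau_{S_\ell(r,c)e}$ is $M_{B^\ell}$.
Accordingly, we split
$$\tau_{X^\ell_{\alpha c}(i)}=\tau_{w_{r,c}}M_{B^\ell}+U_{r,c},\qquad U_{r,c}=\tau_{w_{r,c}}\bigl(\tau_{S_\ell(r,c)e}-M_{B^\ell}\bigr).$$
For the first part, convexity gives, for each $r$,
\begin{equation}\label{eq:mean}
\Bigl\|\E_c\tau_{w_{r,c}}M_{B^\ell}f_c\Bigr\|^2\le\E_c\|M_{B^\ell}f_c\|^2.
\end{equation}

For the second part we use the Fourier transform on $\Gamma$, normalized to preserve norms.
At a character $\chi$, the operator $U_{r,c}$ multiplies the Fourier coefficient by a scalar $A^\chi_{r,c}$.
As $r$ and $c$ vary, these scalars are independent, have mean zero, and have modulus at most $2$.
So by Theorem \ref{thm:matrix}, the matrix $A^\chi$ has norm at most $C_0\sqrt B$, except with probability $4\exp(-B)$.
There are at most $KLT|\Gamma|=2^{O(m^2)}$ choices of $(\ell,\alpha,J,\chi)$, and $B=2^m$.
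For large $m$, we can therefore fix offsets for which all these norm bounds hold.
Parseval's identity then gives
\begin{equation}\label{eq:noise}
\E_r\Bigl\|\E_cU_{r,c}f_c\Bigr\|^2=\frac1{B^3}\sum_\chi\sum_r\Bigl|\sum_cA^\chi_{r,c}\widehat{f_c}(\chi)\Bigr|^2\le\frac{C_0^2}{B^2}\sum_c\|f_c\|^2=\frac{C_0^2}{B}\E_c\|f_c\|^2.
\end{equation}
The lemma follows from (\ref{eq:mean}), (\ref{eq:noise}), and the inequality $\|f+f'\|^2\le2\|f\|^2+2\|f'\|^2$.
\end{proof}

We fix these offsets for the rest of the paper.
The lemma holds for all functions, so we may apply it to functions that depend on the multicut.

\subsection{Induction on Scales}

Fix a multicut $D$ and its staircases.
The staircases of a single type are evenly spread when viewed at height scale $L$.
We will show that each time we merge $B$ classes of types, the result is evenly spread at a scale $B$ times finer, up to a constant factor.
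After $K$ merges, we will have all the types together at scale $1$.

Let $1\le\ell\le K+1$, let $\alpha\in[B]^{\ell-1}$, and let $i$ be a time.
Define a nonnegative function $F_{\alpha,i}$ on $\Gamma$ as follows.
Consider the staircases whose type begins with $\alpha$ and which, at time $i$, are $\ell'$-steady for every level $\ell'\ge\ell$.
Each of them places mass $B^{-(K-\ell+1)}$ at its position at time $i$.
(This mass is the reciprocal of the number of types that begin with $\alpha$.)
The \emph{energy} at stage $\ell$ is
$$\mathcal E_\ell=\E_{\alpha\in[B]^{\ell-1}}\ \E_{i\in[T]}\ \|M_{B^{\ell-1}}F_{\alpha,i}\|^2.$$

\begin{lemma}\label{lem:base}
$\mathcal E_{K+1}\le 2N/L$.
\end{lemma}
\begin{proof}
Here $\alpha$ is a single type $\theta$, and there is no steadiness condition.
So $F_{\theta,i}$ is a sum of $N$ unit masses.
After translating by $-X_\theta(i)$, the mass for the ladder $(\theta,y,b)$ has lateral part $y$ and height in $\{bL,\dots,bL+L-1\}$.
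Different values of $y$ remain different modulo $Z$, since $W_g\le Z$.
These blocks of heights partition $\zz/Z\zz$, and any $L$ consecutive heights meet at most two of them.
Thus $M_LF_{\theta,i}$ is at most $2/L$ everywhere.
Its total mass is $N$, which gives the bound.
\end{proof}

\begin{lemma}\label{lem:step}
For every level $\ell$, we have $\mathcal E_\ell\le C\,\mathcal E_{\ell+1}$, where $C=16(C_0^2+2)$.
\end{lemma}
\begin{proof}
Let $a=B^{\ell-1}$.
Fix a prefix $\alpha\in[B]^{\ell-1}$ and an $\ell$-window $J$, and let $i_0$ be the first time in $J$.
Windows are nested, so the same staircases contribute to $F_{\alpha,i}$ for all $i\in J$.
Call these staircases \emph{active}.

Consider an active staircase $h$, on a ladder $(\theta,y,b)$ whose type begins with $\alpha c$.
The terms $X^{\ell'}_\theta$ with $\ell'>\ell$ are constant on $J$.
The terms with $\ell'<\ell$ depend only on $\alpha$, and we write $Y(i)$ for their sum.
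Define the \emph{anchor} of the staircase to be
$$x_0=\sum_{\ell'>\ell}X^{\ell'}_\theta(i_0)+\bigl(y,\ bL+h(i_0)\bigr).$$
Since the staircase is $\ell$-steady, its position at any time $i\in J$ is
\begin{equation}\label{eq:position}
Y(i)+X^\ell_{\alpha c}(i)+x_0+\delta e\qquad\text{for some }\delta\in[a].
\end{equation}
Let $f_c$ be the function that places mass $B^{-(K-\ell)}$ at the anchor of each active staircase whose type begins with $\alpha c$.
We compare these functions first with stage $\ell$, and then with stage $\ell+1$.

For $\delta\in[a]$, the uniform distribution on $\{\delta,\dots,\delta+a-1\}$ is pointwise at most twice the uniform distribution on $[2a]$.
Applying this to each active staircase in (\ref{eq:position}) gives the pointwise bound
$$0\le M_aF_{\alpha,i}\le 2\,\tau_{Y(i)}\E_c\ \tau_{X^\ell_{\alpha c}(i)}M_{2a}f_c\qquad(i\in J).$$
The common translation $\tau_{Y(i)}$ does not affect the norm.
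We apply Lemma \ref{lem:mix} to the functions $M_{2a}f_c$, and then Lemma \ref{lem:scales} with $2a\le aB$:
\begin{align}
\E_{i\in J}\|M_aF_{\alpha,i}\|^2
&\le\frac{8C_0^2}{B}\E_c\|M_{2a}f_c\|^2+8\E_c\|M_{aB}M_{2a}f_c\|^2\notag\\
&\le 4(C_0^2+2)\E_c\|M_{aB}f_c\|^2.\label{eq:down}
\end{align}

For the second comparison, fix $c$ and $i\in J$.
Every staircase counted in $f_c$ is also counted in $F_{\alpha c,i}$, with the same mass.
For $\delta\in[a]$, the interval $[aB]$ is covered by $\delta+[aB]$ together with $\delta-aB+[aB]$.
So (\ref{eq:position}) gives the pointwise bound
$$0\le\tau_{Y(i)+X^\ell_{\alpha c}(i)}M_{aB}f_c\le M_{aB}F_{\alpha c,i}+\tau_{-aBe}M_{aB}F_{\alpha c,i}.$$
Hence $\|M_{aB}f_c\|^2\le4\|M_{aB}F_{\alpha c,i}\|^2$.
Averaging this over $i\in J$ and substituting into (\ref{eq:down}), we obtain
$$\E_{i\in J}\|M_aF_{\alpha,i}\|^2\le C\,\E_c\ \E_{i\in J}\|M_{aB}F_{\alpha c,i}\|^2.$$
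Averaging over $\alpha$ and $J$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:cut}
$\cut(G,P)\ge TWZ/(8C^K)$.
\end{lemma}
\begin{proof}
Write $F_i$ for $F_{\alpha,i}$ when $\alpha$ is the empty prefix.
Since $M_1$ is the identity, Lemmas \ref{lem:base} and \ref{lem:step} give
$$\sum_{i,x}F_i(x)^2=T\mathcal E_1\le 2C^K\,TN/L.$$
There are $LN$ staircases, each carrying mass $1/L$, so Lemma \ref{lem:steady} gives $\sum_{i,x}F_i(x)\ge TN/2$.
By Lemma \ref{lem:stair}, if $F_i(x)>0$ then $D$ contains a rung at time $i$ whose tail has position congruent to $x$.
So there are at most $|D|$ such pairs $(i,x)$.
By the Cauchy--Schwarz inequality,
$$|D|\ge\frac{(TN/2)^2}{2C^K\,TN/L}=\frac{TNL}{8C^K}=\frac{TWZ}{8C^K}.\qedhere$$
\end{proof}

\section{Setting the Parameters}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Some demand pair is connected, since every ladder connects one.
So the flow is positive, and by Lemmas \ref{lem:flow} and \ref{lem:cut} the gap is at least
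$$\frac{L}{48\cdot 2^d\,C^{dm}}=\frac{L}{2^{O(m)}}.$$
It remains to count.
Since $B^m=L^{1/d}$, we have
$$T=B^2L,\qquad W=(mB^3)^d\,L^{(d+1)/2},\qquad Z=3dmB^3\,L^{1+2/d}.$$
The number of demand pairs is $k=L(6Z/L+1)$, which lies between $L$ and $L^{1+2/d}\,2^{O(m)}$.
The number of nodes is
$$n=2^d\,TW(3Z+1)+2k\le L^{1+\frac{d+1}{2}+1+\frac2d}\cdot2^{O(m)}=L^{\frac{d+5}{2}+\frac2d}\cdot 2^{O(m)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:n}]
Take $d=2$.
The instance has at most $2^{9m^2+O(m)}$ nodes and gap at least $2^{2m^2-O(m)}$.
Given a large $n$, we may choose $m=\frac13\sqrt{\log_2n}-O(1)$ so that the instance has at most $n$ nodes, and then pad it with isolated nodes.
The gap is at least $n^{2/9}/2^{O(\sqrt{\log n})}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:k}]
We may assume $\eps\le1$.
Take $d=\lceil2/\eps\rceil$ and let $m\to\infty$.
Then $L\le k\le L^{1+2/d+o(1)}$, so the gap is at least $k^{1-2/(d+2)-o(1)}$.
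This exceeds $k^{1-\eps}$ for large $m$.
The number of nodes is $L^{O(d)}\le k^{O(1/\eps)}$, where the constant in the exponent is absolute.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sparse}]
This is the usual greedy reduction.
Take the instance from Theorem \ref{thm:n}, and discard any demand pairs that are not connected in $G$.
For nonempty $P'\subseteq P$, let $\mu(P')$ be the maximum concurrent flow of $P'$, so that $\mu(P')\le\flow(G,P)/|P'|$.
Let $\gamma$ be the largest ratio, over all such $P'$, of the minimum sparsity for $P'$ to $\mu(P')$.

Starting from $P'=P$, repeatedly take a sparsest cut of $G$ for $P'$, and drop from $P'$ the pairs that it disconnects.
A step that drops $r$ pairs costs at most $\gamma\cdot\flow(G,P)\cdot r/|P'|$.
The union of these cuts is a multicut for $P$, so
$$\cut(G,P)\le\gamma\,(1+\ln|P|)\cdot\flow(G,P).$$
Since $|P|\le n$, it follows that $\gamma\ge n^{2/9-o(1)}$.
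\end{proof}

\end{document}
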